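\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={15cm,24cm},top=3cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{exm}[thm]{Example}
\theoremstyle{definition}
\newtheorem{notation}[thm]{Notation}
\title{Optimal bounds on spectral functions on manifolds hyperbolic near a point
and under curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

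\begin{abstract}
We find the best possible upper and lower bounds for the local counting function of the
Laplacian at the centre of a hyperbolic ball of radius $R$, for every dimension, radius and
frequency. We also give a closed formula with the optimal remainder constant $\pi/(2R)$.
We then drop the assumption of constant curvature. The local Weyl law holds with remainder
$O(\lambda^{n-1})$ uniformly under lower bounds on the Ricci curvature and the injectivity
radius. If the sectional curvature is bounded, it holds uniformly with the optimal constant.
\end{abstract}

\section{Introduction}

Throughout, $M$ is a Riemannian manifold of dimension $n\ge2$, possibly incomplete, and $\Delta$
is any non-negative self-adjoint extension of the Laplacian on $C_0^\infty(M)$. We write
$E_\lambda$ for the spectral projection of $\Delta$ onto $[0,\lambda^2]$. The value of its
kernel at $(x,x)$ is the local counting function $N_x(\lambda)$. For discrete spectrum, with
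orthonormal eigenfunctions $\Delta\varphi_j=\lambda_j^2\varphi_j$, this is
$\sum_{\lambda_j\le\lambda}|\varphi_j(x)|^2$. By the work of Levitan, Avakumovi\'c and
H\"ormander (see \cite{Hor}),
\begin{equation}\label{weyl}
N_x(\lambda)=c_n\lambda^n+O(\lambda^{n-1}),\qquad c_n=(2\pi)^{-n}\omega_n,
\end{equation}
where $\omega_n$ is the volume of the Euclidean unit ball. B\'erard \cite{Ber} gained a
logarithm under global curvature assumptions. Our concern is how the remainder depends on the
geometry near $x$.

Safarov \cite{Saf} made \eqref{weyl} explicit for Euclidean domains, and Strohmaier and Uski
\cite{SU} did so for hyperbolic surfaces. Mroz and Strohmaier \cite{MS} treated all dimensions.
If the ball of radius $R$ about $x$ is hyperbolic, their main theorem gives
\begin{equation}\label{MS}
N_x(\lambda)\le c_n\lambda^n+nc_n\,\frac{2\nu^2/\pi+\nu}{2R}\Big(\lambda+\frac{\nu}{2R}\Big)^{n-1}
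\end{equation}
and a lower bound of a similar kind. Here $\nu$ is a constant that grows with $n$. The number
$2\nu^2/\pi+\nu$ is about $18.97$ for $n=2,3$ and equals $10\pi$ for $n=4,5$.

For variable curvature, the usual proofs of \eqref{weyl} involve many derivatives of the metric.
Donnelly \cite{Don} showed that the constant in the resulting bound
$\|\varphi_j\|_\infty\le C\lambda_j^{(n-1)/2}$ can be controlled by two-sided bounds on the
sectional curvature and by the injectivity radius. Uniform versions of Weyl's law have been
derived from the heat kernel \cite{CPR,BDY}, with remainders much larger than $\lambda^{n-1}$.
The sharp order is known for the integrated counting function when the coefficients have Lipschitz
or H\"older first derivatives \cite{Zie,Ivr}. Lower bounds on the Ricci curvature and the
injectivity radius control the metric only in $C^\alpha$, $\alpha<1$ \cite{AC}.

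We first solve the problem of \cite{MS} completely. Theorem~\ref{exact} gives the supremum and
the infimum of $N_x(\lambda)$ over all manifolds containing the hyperbolic ball, and
Theorem~\ref{closed} gives the closed formula
\[
|N_x(\lambda)-N_{\Hy^n}(\lambda)|\le nc_n\,\frac{\pi}{2R}\Big(\lambda+\frac{4n}{R}\Big)^{n-1},
\qquad\lambda\ge0 .
\]
Here $N_{\Hy^n}(\lambda)\le c_n\lambda^n$ is the local counting function of hyperbolic space.
Thus $2\nu^2/\pi+\nu$ may be replaced by $\pi$ in every dimension, and by nothing smaller.

We then remove the hyperbolicity. If $M$ is complete with $\Ric\ge-(n-1)\kappa^2$ and injectivity
radius at least $2R$, then Theorem~\ref{ricci} gives
\[
|N_x(\lambda)-c_n\lambda^n|\le C_n\,\Lambda(\lambda+\Lambda)^{n-1},\qquad\Lambda=\kappa+1/R .
\]
If the sectional curvature is bounded and the injectivity radius at $x$ is at least $R$, then
Theorem~\ref{bounded} gives
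\[
|N_x(\lambda)-c_n\lambda^n|\le nc_n\Big(\frac{\pi}{2R}+o(1)\Big)\lambda^{n-1},
\]
where the $o(1)$ depends only on $n$, $R$ and the curvature bound. Both hypotheses can be
localised at $x$, and no derivative of the curvature enters. To our knowledge these two uniform
estimates are new. We do not evaluate $C_n$, and we give no rate for the $o(1)$.

Several of our tools are borrowed. The majorants in Section~2 are of Beurling--Selberg type, and
their construction follows Holt and Vaaler \cite{HV}. The inequality in Theorem~\ref{exact} is
a version of Krein's Chebyshev--Markov inequality for one-dimensional boundary problems
\cite{Kre}; see also Marchenko \cite{Mar} for Tauberian estimates in that setting. What we add
there is the passage to manifolds and the proof of optimality among closed ones. The pointwise
bound in Lemma~\ref{geom} is due to Brocks \cite{Bro}. We also use Pleijel's Tauberian formula
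\cite{Ple} and the Rellich--Morawetz identity.

Section~2 constructs test functions whose integrals depend only on a ball. Section~3 contains the
four theorems and their proofs. Section~4 draws consequences for eigenvalues and eigenfunctions.

\section{The wave kernel and extremal test functions}

We call the ball $B_R=B_R(x)$ \emph{regular} if $\exp_x$ is defined on the open ball of radius $R$
in $T_xM$ and embeds it. We write $r$ for the distance from $x$.

An operator $H$ is \emph{admissible} for $B_R$ if it is non-negative and self-adjoint in a Hilbert
space containing $L^2(B_R)$ as a closed subspace, and extends the Laplacian on $C_0^\infty(B_R)$.
By elliptic regularity, evaluation at $x$ is a bounded functional on the range of the spectral
projection $E_\lambda$ of $H$ onto $[0,\lambda^2]$. We denote the vector representing it by
$E_\lambda\delta_x$ and put $N_x(\lambda)=\|E_\lambda\delta_x\|^2$. For $H=\Delta$ this agrees
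with the earlier definition.

\begin{lem}\label{local}
Let $B_R$ be regular. Every admissible operator satisfies $N_x(\lambda)\le C(1+\lambda)^n$, with
$C$ depending only on the ball. If $h$ is even and entire of exponential type at most $2R$, and
$h(\tau)=O(|\tau|^{-n-1})$ on $\R$, then $\int h\,\dd N_x$ is the same for all admissible operators.
\end{lem}

\begin{proof}
Let $f\in C_0^\infty(B_\eps)$. For $|t|<R-\eps$ the solution of the wave equation with data $(f,0)$
stays in $C_0^\infty(B_R)$, so it equals $\cos(t\sqrt H)f$. Therefore
\[
\langle\cos(t\sqrt H)f,f\rangle=2\|\cos(\tfrac t2\sqrt H)f\|^2-\|f\|^2
\]
is independent of $H$ for $|t|<2(R-\eps)$. Letting $f\to\delta_x$ proves the second claim for
Schwartz functions $h$ with $\operatorname{supp}\hat h\subset(-2R,2R)$.

Choose such an $h\ge0$ with $h\ge1$ on $[0,1]$ and $\operatorname{supp}\hat h\subset(-R,R)$. For
$\lambda\ge1$ we have $N_x(\lambda)\le\int h(\tau/\lambda)\,\dd N_x$. The right side can be computed
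on a closed manifold containing $B_{R/2}$, and is $O(\lambda^n)$ by \eqref{weyl}. For general $h$,
apply dominated convergence to $h((1-\eps)\tau)h_0(\eps\tau)$, where $h_0$ is an even Schwartz
function with $h_0(0)=1$ and $\operatorname{supp}\hat h_0\subset(-R,R)$.
\end{proof}

Let $\one$ denote the indicator function of $(-\infty,0]$.

\begin{lem}\label{major}
Let $K(s)=e^{cs}\prod_j(1-s/s_j)e^{s/s_j}$, where $c$ and the $s_j$ are real and
$0<\sum s_j^{-2}<\infty$. There are entire functions $\chi^+$ and $\chi^-=\chi^+-K$ with
$|\chi^+|\le1+2|K|$ on $\C$, and a function $P:\R\to[0,1]$ with $P(0)=0$, such that on $\R$
\[
\chi^+=\one+KP,\qquad\chi^-=\one-K(1-P).
\]
If $K$ is even, then $P(s)=\frac12+\frac12\operatorname{sign}(s)\,\E e^{-|sX|}$ for $s\ne0$, where
$X$ is a random variable with characteristic function $1/K(iy)$.
\end{lem}

\begin{proof}
Let $X=-c+\sum_j(\xi_j-1)/s_j$, where the $\xi_j$ are independent exponential variables of mean one.
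Then $\E e^{sX}=1/K(s)$ for $|\re s|<\sigma:=\min|s_j|$. Hence the two expressions
\[
K(s)\big(\mathbb P(X\ge0)+\E[e^{sX};X<0]\big),\qquad
1+K(s)\big(\mathbb P(X\ge0)-\E[e^{sX};X\ge0]\big)
\]
agree in this strip. The first is holomorphic for $\re s>-\sigma$ and the second for
$\re s<\sigma$, so together they define an entire function $\chi^+$. Take for $P(s)$ the first
bracket if $s>0$ and the second if $s\le0$. If $K$ is even, then $X$ is symmetric and has no atoms.
\end{proof}

We shall apply this to
\begin{equation}\label{K}
K(s)=\sinc^2(\alpha s)\,\sinc^{2l}(s/L),\qquad l=\lfloor n/2\rfloor,\quad\alpha=R-l/L>0,
\end{equation}
where $\sinc t=\sin t/t$. This function has type $2R$ and is $O(|s|^{-n-1})$. Put $b^+=KP$ and
$b^-=K(1-P)$.

\begin{lem}\label{compare}
If $N_x$ and $\widetilde N_x$ come from two admissible operators for $B_R$, then
\begin{equation}\label{comp}
\pm\big(N_x(\lambda)-\widetilde N_x(\lambda)\big)\le
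\int\big(b^\pm(\tau-\lambda)+b^\pm(-\tau-\lambda)\big)\,\dd\widetilde N_x(\tau).
\end{equation}
The even part of $b^\pm$ is $K/2$, and
\begin{equation}\label{mom}
\int b^\pm\,\dd s\le\frac{\pi}{2\alpha},\qquad
\Big|\int s\,b^\pm\,\dd s\Big|\le\frac{\pi^2}{6\alpha^2}.
\end{equation}
\end{lem}

\begin{proof}
For $\tau\ge0$ the function $\chi^\pm(\tau-\lambda)+\chi^\pm(-\tau-\lambda)-1$ equals
$\one(\tau-\lambda)$ plus or minus the non-negative integrand in \eqref{comp}. Lemma~\ref{local}
applies to it and gives \eqref{comp}. Next, $\int K\le\pi/\alpha$. The density of $X$ is at most
$\frac1{2\pi}\int(\alpha y/\sinh\alpha y)^2\,\dd y=\pi/(6\alpha)$, so
$\E e^{-|sX|}\le\pi/(3\alpha|s|)$. These two bounds give \eqref{mom}.
\end{proof}

\section{Estimates}

\subsection{Optimal estimates on manifolds hyperbolic near $x$}

In this subsection $B_R$ is isometric to a ball in $\Hy^n$. Let $A(r)=n\omega_n\sinh^{n-1}r$, and let
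\[
\Phi(r,z)={}_2F_1\big(\tfrac{n-1}2+it,\tfrac{n-1}2-it;\tfrac n2;-\sinh^2\tfrac r2\big),\qquad
z=\tfrac{(n-1)^2}4+t^2,
\]
be the regular solution of $-(A\Phi')'=zA\Phi$ with $\Phi(0,z)=1$. We use the following standard
facts (see \cite{ST}). The functions $\Phi(R,\tau^2)$ and $\Phi'(R,\tau^2)$ are entire in $\tau$ of
type $R$. For real $\tau\to\infty$ they are $O(\tau^{-(n-1)/2})$ and $O(\tau^{1-(n-1)/2})$
respectively. Moreover $|\Phi(r,\tau^2)|\le1$ for real $\tau$, and for $1/\tau\le r\le R$
\begin{equation}\label{sph}
A(r)\Phi(r,\tau^2)^2=\frac{2}{\pi nc_n\tau^{n-1}}
\Big(\cos^2\big(\tau r-\tfrac{(n-1)\pi}4\big)+O\big(\tfrac1{\tau r}\big)\Big).
\end{equation}

\begin{notation}
Fix $\lambda\ge0$ and put $\phi_0=\Phi(R,\lambda^2)$, $\phi_1=\Phi'(R,\lambda^2)$. Define
\[
\begin{array}{lll}
\gamma=0,& Q(z)=\phi_0\Phi'(R,z)-\phi_1\Phi(R,z),&\text{if }\phi_0\phi_1\le0,\\[2pt]
\gamma=\phi_1/(\lambda^2\phi_0),& Q(z)=\Phi'(R,z)-\gamma z\Phi(R,z),&\text{if }\phi_0\phi_1>0.
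\end{array}
\]
Let $z_j$ be the zeros of $Q$. One of them is $\lambda^2$, and we shall see that they are simple and
non-negative. Put
\[
\frac1{w_j}=\int_0^R\Phi(r,z_j)^2A\,\dd r+\gamma A(R)\Phi(R,z_j)^2,\qquad
N^+(\lambda)=\sum_{z_j\le\lambda^2}w_j,\qquad N^-(\lambda)=\sum_{z_j<\lambda^2}w_j .
\]
\end{notation}

\begin{thm}\label{exact}
If $B_R(x)$ is hyperbolic, then for all $\lambda\ge0$
\[
N^-(\lambda)\le N_x(\lambda-0)\le N_x(\lambda)\le N^+(\lambda).
\]
Neither bound can be improved for any $\lambda$. If $\phi_0\phi_1\le0$, both are attained by $M=B_R$
with the boundary condition $\phi_0\partial_rf=\phi_1f$. If $\phi_0\phi_1\ne0$, then $N^+(\lambda)$ is
the supremum and $N^-(\lambda)$ the infimum of $N_x(\lambda)$ over all closed manifolds containing
the ball.
\end{thm}

\begin{proof}
\emph{The extremal operator.} If $\phi_0\phi_1\le0$, let $H$ be the Laplacian on $B_R$ with the stated
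boundary condition. It is non-negative because of the sign of $\phi_0\phi_1$. If $\phi_0\phi_1>0$, let
$H$ be the operator in $L^2(B_R)\oplus\C$ defined by the form $\int|\nabla f|^2$ on the functions in
$H^1(B_R)$ that are constant on the boundary, the squared Hilbert norm being
$\int|f|^2+\gamma A(R)|f(R)|^2$.

In both cases $H$ is admissible and has discrete spectrum. Only radial eigenfunctions contribute at
$x$. These are the $\Phi(\cdot,z_j)$, with squared norms $1/w_j$. So $z_j\ge0$, and the local counting
function $N^*$ of $H$ satisfies $N^*(\lambda)=N^+(\lambda)$ and $N^*(\lambda-0)=N^-(\lambda)$. Green's
formula
\[
A(R)\big(\Phi'(R,z)\Phi(R,z_j)-\Phi(R,z)\Phi'(R,z_j)\big)=(z_j-z)\int_0^R\Phi(r,z)\Phi(r,z_j)A\,\dd r
\]
shows that $Q'(z_j)$ is a non-zero multiple of $1/w_j$. Hence the zeros are simple.

\emph{The inequalities.} Define $K$ by
\[
K(z-\lambda^2)=c\,\frac{Q(z)^2}{(z-\lambda^2)^2}\quad(\gamma=0),\qquad
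K(z-\lambda^2)=c\,\frac{Q(z)^2}{z(z-\lambda^2)^2}\quad(\gamma>0),
\]
where $c>0$ is chosen so that $K(0)=1$. Note that $Q(0)=0$ when $\gamma>0$. Thus $K$ is entire of
order $1/2$ with real zeros, and Lemma~\ref{major} applies by Hadamard's theorem.

In both cases $K(\tau^2-\lambda^2)$ has type $2R$ in $\tau$. On $\R$ it is non-negative and
$O(|\tau|^{-n-1})$, and it vanishes at $\tau^2=z_j$ unless $z_j=\lambda^2$. Since $\chi^+(0)=1$ and
$\chi^-(0)=0$, Lemma~\ref{local} gives
\begin{equation}\label{quad}
\int\chi^\pm(\tau^2-\lambda^2)\,\dd N_x=\int\chi^\pm(\tau^2-\lambda^2)\,\dd N^*=N^\pm(\lambda).
\end{equation}
For $\tau\ge0$ the integrand with $\chi^+$ majorises the indicator of $[0,\lambda]$, and the one with
$\chi^-$ minorises that of $[0,\lambda)$. The inequalities follow.

\emph{Closed manifolds.} Given $a\ge0$ and $V>0$, continue $A$ to $[0,R+2\eps]$ as the area function of
a smooth rotationally symmetric metric on the $n$-sphere, as follows. On $[R,R+\eps]$ arrange that
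$\int A^{-1}\to a$ and $\int A\to0$ as $\eps\to0$, with $A(R+\eps)=A(R)$. On $[R+\eps,R+2\eps]$ let $A$
first increase and then decrease to zero, with $\int A=V$. The radial solution that is regular at the
far pole satisfies
\[
A\psi'(r)=z\int_r^{R+2\eps}A\psi,\qquad\psi(r)=1-\int_r^{R+2\eps}\psi' .
\]
On the second interval $A(r)^{-1}\int_r^{R+2\eps}A$ is bounded, so $(\psi,A\psi')\to(1,Vz)$ at
$R+\eps$. Crossing the first interval gives $(\psi,A\psi')\to(1-aVz,Vz)$ at $R$. Both limits are locally
uniform in $z$. The radial eigenvalues are the zeros of the Wronskian of $\Phi$ and $\psi$, and this
converges to
\[
(1-aVz)A(R)\Phi'(R,z)-Vz\,\Phi(R,z).
\]
If $\phi_0\phi_1>0$, take $a=0$ and $V=\gamma A(R)$ to obtain $A(R)Q(z)$. If $\phi_0\phi_1<0$, take
$aA(R)=-\phi_0/\phi_1$, divide by $V$ and let $V\to\infty$ to obtain a non-zero multiple of $zQ(z)$.

Now carry this out for $\lambda'$ in place of $\lambda$, and let $\lambda'\to\lambda$ from one side. By
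Hurwitz's theorem, a diagonal sequence gives closed manifolds whose radial eigenvalues converge to the
$z_j$, with the one that tends to $\lambda^2$ lying on the chosen side. If $\phi_0\phi_1<0$ there is also
the eigenvalue $0$, whose weight $1/\mathrm{vol}(M)$ tends to zero.

For approach from the left, $\chi^+-\one$ tends to zero at the eigenvalues converging to the $z_j$. For
approach from the right, $\chi^--\one$ does. The tails of the integrals are uniformly small by
Lemma~\ref{local}. So \eqref{quad} gives $N_x(\lambda)\to N^+(\lambda)$ in the first case and
$N_x(\lambda)\to N^-(\lambda)$ in the second.
\end{proof}

The function $N_{\Hy^n}$ is given by the Plancherel density (cf.\ \cite[Section~2]{MS}). It vanishes on
$[0,\frac{n-1}2]$, and for $\tau^2=\frac{(n-1)^2}4+t^2$ with $t>0$,
\begin{equation}\label{planch}
N_{\Hy^n}'(\tau)=nc_n\,\frac\tau t\,\bigg|\frac{\Gamma(\frac{n-1}2+it)}{\Gamma(it)}\bigg|^2\le nc_n\tau^{n-1}.
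\end{equation}
The inequality holds because the squared quotient is $t^2$ (for odd $n$) or $t\tanh\pi t$ (for even $n$)
times factors $t^2+j^2$ with $0<j<\frac{n-1}2$. The same product shows that
$N_{\Hy^n}(\lambda)=c_n\lambda^n+o(\lambda^{n-1})$.

\begin{thm}\label{closed}
If $B_R(x)$ is hyperbolic, then for all $\lambda\ge0$
\begin{equation}\label{cf}
|N_x(\lambda)-N_{\Hy^n}(\lambda)|\le nc_n\,\frac\pi{2R}\Big(\lambda+\frac{4n}R\Big)^{n-1}.
\end{equation}
The factor $\pi/(2R)$ is optimal on both sides: as $\lambda\to\infty$,
\[
N^\pm(\lambda)=c_n\lambda^n\pm nc_n\frac\pi{2R}\lambda^{n-1}+o(\lambda^{n-1}).
\]
\end{thm}

\begin{proof}
Put $p=n-1$. By \eqref{comp} and \eqref{planch} it suffices to choose $L$ in \eqref{K} so that
\[
I:=\int_\R b^\pm(s)|\lambda+s|^p\,\dd s\le\frac\pi{2R}\Big(\lambda+\frac{4n}R\Big)^p .
\]
This inequality is invariant under scaling, so let $R=1$. Take $L=\lambda/p+3l$. Then
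$1/\alpha\le\min(3/2,\,1+lp/\lambda)$.

Let $p\ge2$. By Taylor's formula,
\[
|\lambda+s|^p\le\lambda^p+p\lambda^{p-1}s+\tfrac12p(p-1)s^2(\lambda+|s|)^{p-2}.
\]
Since $s^2K\le\alpha^{-2}\min(1,L/|s|)^{2l}$ and $2l\ge p$, we have
\[
\int b^\pm s^2(\lambda+|s|)^{p-2}\,\dd s\le2\alpha^{-2}L(\lambda+L)^{p-2}.
\]
Also $(\lambda+L)^{p-2}\le e(\lambda+2n)^{p-2}$ and $(p-1)L\le\lambda+\frac32n^2$. With \eqref{mom} this gives
\begin{align*}
\tfrac2\pi I-\lambda^p&\le p\big(l+\tfrac{3\pi}4\big)\lambda^{p-1}
+\tfrac{9e}{2\pi}\,p\big(\lambda+\tfrac32n^2\big)(\lambda+2n)^{p-2}\\
&\le p\big((\tfrac n2+7)\lambda+6n^2\big)(\lambda+2n)^{p-2}\le4np(\lambda+2n)^{p-1}.
\end{align*}
The last expression is at most $(\lambda+4n)^p-\lambda^p$, by convexity of $t^{p-1}$.

For $p=1$ we have $L=\lambda+3$ and $\int b^\pm s^2\le\pi L/(2\alpha^2)$. The inequality
$|\lambda+s|\le((\lambda+s)^2+L^2)/(2L)$ gives
\[
\tfrac2\pi I\le\frac1\alpha\Big(\lambda+\frac9{2L}\Big)+\frac\pi{3\alpha^2}+\frac1{2\alpha^2}\le\lambda+7 .
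\]
This proves \eqref{cf} for every admissible operator.

In particular \eqref{cf} holds for $N^\pm(\lambda)$. The difference $N^+(\lambda)-N^-(\lambda)$ is the
weight at $z_j=\lambda^2$. By \eqref{sph}, and since $\gamma\phi_0^2=O(\lambda^{-n})$, this weight is
asymptotic to $nc_n\pi R^{-1}\lambda^{n-1}$. So both sides of \eqref{cf} are attained asymptotically.
\end{proof}

\begin{exm}
Let $n=2$ and $d=2R$. The remainder in \eqref{MS} is about $3.02\,(\lambda+4.73/d)/d$. The one in
\eqref{cf} is $0.5\,(\lambda+16/d)/d$, which is smaller for every $\lambda$. In higher dimensions
\eqref{cf} improves on \eqref{MS} once $\lambda R$ is large enough, and for small $\lambda R$ one should
use Theorem~\ref{exact}.
\end{exm}

\subsection{Estimates under a lower bound on the Ricci curvature}

\begin{thm}\label{ricci}
Suppose that $B_R(x)$ is regular, that $\Ric(\partial_r,\partial_r)\ge-(n-1)\kappa^2$ on it, and that no
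unit speed geodesic $(-R,R)\to M$ centred at $x$ contains a pair of conjugate points. Put
$\Lambda=\kappa+1/R$. Then
\[
|N_x(\lambda)-c_n\lambda^n|\le C_n\,\Lambda(\lambda+\Lambda)^{n-1}\qquad\text{for all }\lambda\ge0,
\]
where $C_n$ depends only on $n$.
\end{thm}

The first and last hypotheses hold if $M$ is complete with injectivity radius at least $2R$. The round
sphere shows that the term $1/R$ is needed, and Example~\ref{lens} shows that the term $\kappa$ is needed
even at high frequency.

We shall compare the resolvent with the Euclidean one. An estimate linear in the error would lose a factor
$\log\lambda$, so we use an identity in which the unknown resolvent enters only at second order. In this
subsection $C$ denotes constants depending only on $n$.

\begin{notation}
In polar coordinates write the volume form as $\theta(r,\omega)r^{n-1}\dd r\,\dd\omega$. Put
$m=\partial_r\log\theta$ and $A_0=n\omega_nr^{n-1}$. We identify radial functions on $\R^n$ and on $B_R$.
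If $\Delta_0$ is the Euclidean Laplacian, they satisfy $\Delta u=\Delta_0u-mu'$.

Fix a radial $v_1\in C_0^\infty(\R^n)$ with $v_1\ge0$, integral one and support in $r<1/2$. Put
$v=\lambda^nv_1(\lambda r)$ and
\[
S(z)=\langle(\Delta-z)^{-1}v,v\rangle_{L^2(M)},\quad
S_0(z)=\langle(\Delta_0-z)^{-1}v,v\rangle_{L^2(\R^n)},\quad T=S-S_0 .
\]
\end{notation}

Let $\lambda/2\le|k|\le2\lambda$, $y=\im k>0$ and $z=k^2$. The function $u=(\Delta_0-z)^{-1}v$ is the
convolution of $v$ with $\frac i4(k/2\pi r)^{n/2-1}H^{(1)}_{n/2-1}(kr)$. Scaling to $\lambda=1$ and using
the asymptotics of the Hankel function, we get
\begin{equation}\label{hankel}
\begin{gathered}
|u|+|S_0(z)|\le C\lambda^{n-2},\qquad A_0\big(\lambda^2|u|^2+|u'|^2\big)\le C\lambda^{n-1}e^{-2yr},\\
A_0|u'-iku|^2\le Cr^{-2}\lambda^{n-3}e^{-2yr}\quad(r\ge1/\lambda).
\end{gathered}
\end{equation}

\begin{lem}\label{geom}
Assume the hypotheses of Theorem~\ref{ricci} with $R\ge3$ and $\kappa\le1$. Then for every $\omega$,
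\[
\sup_{r\le1}|m(r,\omega)|+\int_0^1|m(r,\omega)|\,\frac{\dd r}r\le C .
\]
\end{lem}

\begin{proof}
Put $q=(n-1)(\coth r-1/r)-m$. The mean curvature $h=(n-1)/r+m$ of the spheres satisfies the Riccati
inequality $h'+h^2/(n-1)\le n-1$, which gives $q'+2q\coth r\ge0$. So $q\sinh^2r$ is non-decreasing and
$q\ge0$.

Let $J_\pm(t)=tI+O(t^3)$ be the normal Jacobi tensors along the rays in the directions $\pm\omega$, written
in a parallel frame. Then $Y_\pm(t)=J_\pm(t)\int_t^2(J_\pm^{\top}J_\pm)^{-1}\dd s$ are Jacobi tensors with
$Y_\pm(2)=0$, $Y_\pm(0)=I$ and
\[
Y_\pm'(0)=\int_0^2\big((J_\pm^{\top}J_\pm)^{-1}-s^{-2}I\big)\dd s-\tfrac12I .
\]
For a normal vector $e$, the fields $Y_\pm e$ join to a broken Jacobi field on $[-2,2]$ that vanishes at both
ends. Its index is $-\langle(Y_+'(0)+Y_-'(0))e,e\rangle$, and this is non-negative because there are no
conjugate points. Hence $\tr Y_+'(0)+\tr Y_-'(0)\le0$.

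By the inequality of arithmetic and geometric means,
\[
\tr(J^{\top}J)^{-1}\ge(n-1)s^{-2}\theta^{-2/(n-1)}\ge s^{-2}(n-1-2\log\theta).
\]
Therefore $\sum_\pm\int_0^2-\log\theta(s,\pm\omega)\,s^{-2}\dd s\le(n-1)/2$. Since
$\int_0^sq\le-\log\theta+(n-1)s^2/6$ and $q\ge0$, we obtain
\[
\int_0^2q(r,\omega)\Big(\frac1r-\frac12\Big)\dd r=\int_0^2s^{-2}\int_0^sq\,\dd r\,\dd s\le\frac76(n-1).
\]
So $\int_0^{3/2}q\,\dd r/r\le C$. By monotonicity of $q\sinh^2r$, we also have
$q(r)\le C\int_r^{3r/2}q\,\dd s/s\le C$ for $r\le1$.
\end{proof}

\begin{lem}\label{taub}
Suppose that $B_{1/\lambda}$ is regular and that $|m|\le\mu\le\lambda/2$ on it. Then
$N_x(\lambda)\le C\lambda^n$, and for $0<\beta_0\le1/40$
\[
|N_x(\lambda)-c_n\lambda^n|\le C\Big(\mu\lambda^{n-1}+\beta_0\lambda^n+\beta_0\lambda^2|T(\lambda^2e^{2i\beta_0})|
+\lambda^2\int_{\beta_0}^{\pi/2}|T(\lambda^2e^{2i\beta})|\,\dd\beta\Big).
\]
\end{lem}

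\begin{proof}
Put $a=1/(2\lambda)$, and let $[\varphi](r)$ be the integral of $\varphi$ over the geodesic sphere of radius
$r$, divided by $A_0(r)$. The divergence theorem gives
\begin{equation}\label{mean}
[\varphi]'(r)=-\frac1{A_0(r)}\int_0^r[\Delta\varphi]A_0\,\dd s+[m\varphi](r).
\end{equation}

\emph{Step 1: a mean value bound.} Let $\Omega$ be the supremum of $[|\varphi|^2](r)$ over $r\le a$ and over
unit vectors $\varphi$ in the range of $E_\lambda$. It is finite by elliptic regularity. For such $\varphi$ we
have $\Delta|\varphi|^2\le\lambda^2(|\varphi|^2+|\lambda^{-2}\Delta\varphi|^2)$, and $\lambda^{-2}\Delta\varphi$
lies in the range of $E_\lambda$ and has norm at most one. By \eqref{mean}, the function $I=[|\varphi|^2]$
satisfies
\[
-I'\le(2\lambda^2r/n+\mu)\Omega\ \text{ on }(0,a),\qquad-I'\le2\lambda^2/A_0(a)+\mu I\ \text{ on }(a,2a).
\]
Also $\int_a^{2a}I\le1/A_0(a)$. Integrate from $r\le a$ to $s\in(a,2a)$ and average over $s$. This gives
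$\Omega\le\frac38\Omega+C\lambda^n$. So $N_x(\lambda)\le\Omega\le C\lambda^n$, and
$[|\varphi|]\le C\lambda^{n/2}$ on $[0,a]$.

\emph{Step 2: replacing $\delta_x$ by $v$.} The operator $\mathcal Vg(r)=\int_0^rA_0(s)^{-1}\int_0^sgA_0$ has
norm $a^2/(2n)\le(4\lambda)^{-2}$ on $C[0,a]$. For $\varphi$ in the range of $E_\lambda$, \eqref{mean} gives
\[
[\varphi]=\varphi(x)-\mathcal V[\Delta\varphi]+O(\mu\lambda^{n/2-1}\|\varphi\|).
\]
We iterate this, using $\|\Delta^j\varphi\|\le\lambda^{2j}\|\varphi\|$, and integrate against $vA_0$. The result is
\[
\langle\varphi,v\rangle=(F(\Delta)\varphi)(x)+O(\mu\lambda^{n/2-1}\|\varphi\|),\qquad
F(z)=\sum_{j\ge0}(-z)^j\int_0^a(\mathcal V^j1)\,vA_0\,\dd r .
\]
For $|z|\le2\lambda^2$ we have $|F-1|\le1/7$. Thus
$\|F(\Delta)^{-1}E_\lambda v-E_\lambda\delta_x\|\le C\mu\lambda^{n/2-1}$. If $\nu$ is the spectral measure of $v$
for $\Delta$ and $g=F^{-2}$, it follows that
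\begin{equation}\label{smear}
N_x(\lambda)=\int_{[0,\lambda^2]}g\,\dd\nu+O(\mu\lambda^{n-1}).
\end{equation}
On $\R^n$ the same identity holds with the same $g$ and no error term.

\emph{Step 3: Pleijel's formula.} Let $z_0=\lambda^2e^{2i\beta_0}$ and $\eta=\im z_0$. The points $z_0$ and
$\bar z_0$ cut the circle $|z|=\lambda^2$ into a long arc $\Gamma$ and a short arc $\Gamma'$. For real
$t\ne\lambda^2$,
\[
\int_{\Gamma'}\frac{g(z)}{z-t}\,\dd z=\frac1{z_0-t}\int_{\Gamma'}g\,\dd z+O\Big(\frac{\eta^2}{|z_0-t|^2}\Big).
\]
If $|t-\lambda^2|\ge10\eta$, this follows from $|z-z_0|\le2\eta$. Otherwise it suffices that the left side is
bounded. This holds because $|g(z)-g(t)|\le C\lambda^{-2}|z-t|$, and because $\int_{\Gamma'}\dd z/(z-t)$ is $i$
times a change of argument.

By Cauchy's formula we therefore have, for $t\ge0$,
\[
g(t)\one(t-\lambda^2)+\frac1{2\pi i}\int_\Gamma\frac{g(z)}{t-z}\,\dd z
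=\frac1{2\pi i(z_0-t)}\int_{\Gamma'}g\,\dd z+O\Big(\frac{\eta^2}{|z_0-t|^2}\Big),
\]
the case $t=\lambda^2$ following by continuity from the left. Since
$\int\eta\,|z_0-t|^{-2}\dd\nu=\im S(z_0)$, integration gives
\[
\Big|\int_{[0,\lambda^2]}g\,\dd\nu+\frac1{2\pi i}\int_\Gamma gS\,\dd z\Big|\le C\eta|S(z_0)| .
\]
Subtract the Euclidean version, and use \eqref{smear}, \eqref{hankel} and $T(\bar z)=\overline{T(z)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ricci}]
Rescale the metric so that $\Lambda=1/3$. Then Lemma~\ref{geom} applies, and so does Lemma~\ref{taub} with
$\mu=C$ for all $\lambda\ge\lambda_0(n)$. For $\lambda\le\lambda_0$ the theorem follows from
$N_x(\lambda)\le N_x(\lambda_0)\le C$.

Let $\varrho(r)$ be a fixed cut-off that equals $1$ on $[0,1/2]$ and is supported in $r<1$. Then
\[
(\Delta-z)(\varrho u)=v-f,\qquad f=m(\varrho u)'+2\varrho'u'+\big(\varrho''+\tfrac{n-1}r\varrho'\big)u .
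\]
Hence $(\Delta-z)^{-1}v=\varrho u+(\Delta-z)^{-1}f$, and likewise with $z$, $u$, $f$ replaced by their complex
conjugates. Using both relations we obtain
\begin{equation}\label{second}
T(z)=\int_Muv\,(1-\theta^{-1})+\int_Mf\varrho u+\int_Mf\,(\Delta-z)^{-1}f .
\end{equation}

Let $k=\lambda e^{i\beta}$ with $1/\lambda\le\beta\le\pi/2$, so that $y\ge2\lambda\beta/\pi$. We estimate the
three terms by \eqref{hankel} and Lemma~\ref{geom}. The first is $O(\lambda^{n-3})$, because
$\theta=1+O(1/\lambda)$ on the support of $v$. The second is at most
\[
C\lambda^{n-2}\Big(y^{-2}+\int_0^1\bar m(r)e^{-2yr}\dd r\Big),\qquad\bar m(r)=\int|m(r,\omega)|\,\dd\omega .
\]
For the third, $\|f\|^2\le C\lambda^{n-1}/y$ and $\operatorname{dist}(z,[0,\infty))\ge|k|y$, so it is at most
$C\lambda^{n-2}y^{-2}$.

Now take $\beta_0=1/\lambda$. Then $|T(\lambda^2e^{2i\beta_0})|\le C\lambda^{n-2}$, and
\[
\lambda^2\int_{\beta_0}^{\pi/2}|T(\lambda^2e^{2i\beta})|\,\dd\beta
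\le C\lambda^{n-1}\Big(1+\int_0^1\bar m(r)\frac{\dd r}r\Big)\le C\lambda^{n-1}.
\]
The theorem follows from Lemma~\ref{taub}.
\end{proof}

\subsection{The optimal constant for bounded curvature}

\begin{thm}\label{bounded}
Given $n\ge2$ and $\kappa,R>0$, there is a function $\varepsilon(\lambda)$, tending to zero as
$\lambda\to\infty$, with the following property. If $B_R(x)$ is regular and its sectional curvatures lie in
$[-\kappa^2,\kappa^2]$, then
\[
|N_x(\lambda)-c_n\lambda^n|\le nc_n\Big(\frac\pi{2R}+\varepsilon(\lambda)\Big)\lambda^{n-1},\qquad\lambda\ge1 .
\]
The constant $\pi/(2R)$ cannot be lowered.
\end{thm}

The last assertion follows from Theorems~\ref{exact} and~\ref{closed} by scaling. The constant is also attained
by the unit sphere, with $R=\pi$. For one fixed smooth metric the estimate could be deduced from the wave
parametrix and Lemma~\ref{compare}; the point here is that it is uniform.

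We shall continue the ball to a manifold on which waves issuing from $x$ do not return. Fix $R'<R''<R$. Write the
metric as $\dd r^2+r^2\mathsf g_r$, and let $U$ be the shape operator of the geodesic spheres. For a parallel unit
normal field $e$, the function $\langle Ue,e\rangle$ satisfies $h'\le\kappa^2-h^2$ and is finite on $(0,R)$. So it is
at least $-\kappa\coth\kappa(R-r)$. Together with the Hessian comparison theorem, this gives $|U-1/r|\le Cr$ for
$r\le R''$. Consequently
\[
\partial_rm=-2m/r-|U-1/r|^2-\Ric(\partial_r,\partial_r)
\]
is bounded there.

Choose a smooth function $\phi$ with values in $[0,R'']$ such that $\phi(r)=r$ on $[0,R']$ and $\phi$ is constant for
$r\ge R$. Let $\widetilde M$ be $\R^n$ with the metric $\dd r^2+r^2\mathsf g_{\phi(r)}$. It is complete and contains
$B_{R'}$. From now on $\mathsf g_r$, $m$, $\Delta$ and $T$ refer to $\widetilde M$. Then
\begin{equation}\label{class}
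|\partial_r\mathsf g_r|_{\mathsf g_r}+|m|\le Cr,\qquad|\partial_rm|\le C,\qquad
\partial_r\mathsf g_r=0\ \text{ and }\ m=0\ \text{ for }r\ge R,
\end{equation}
with $C$ depending only on $n,\kappa,R,R'$. We consider an arbitrary sequence of such manifolds together with
frequencies $\lambda\to\infty$, and suppress the index.

\begin{lem}\label{out}
There is $y_0$, depending only on the bounds \eqref{class}, with the following property. Fix $y>y_0$ and
$\delta>0$, and let $z=(\lambda+iy)^2$. Suppose that $f$ is smooth and supported in $\delta\le r\le R$, with
$\|f\|+\|\partial_rf-i\lambda f\|=O(\lambda)$. Then $w=(\Delta-z)^{-1}f$ satisfies
\[
\|w\|=O(1),\qquad\|\partial_rw-i\lambda w\|_{L^2(r\ge\delta)}=o(\lambda).
\]
\end{lem}

\begin{proof}
Pairing the equation with $w$ gives $\|w\|=O(1)$, $\|\nabla w\|=O(\lambda)$ and
$\im\langle f,w\rangle=-2\lambda y\|w\|^2$. Put $\mathcal L=|\nabla w|^2-\lambda^2|w|^2$. Pairing with $bw$ gives
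\begin{equation}\label{lag}
\int b\,\mathcal L=O(\lambda)\qquad\text{for every fixed bounded Lipschitz function }b(r).
\end{equation}

\emph{Step 1: the Rellich--Morawetz identity.} Let $Z=\psi(r)\partial_r$, where $\psi$ is smooth and
non-decreasing, is a multiple of $r$ near $0$, and equals $1$ for $r\ge\delta$. Let $\nabla^{\top}$ denote the
gradient along the spheres, and put
\[
\mathcal E=\|\nabla w-i\lambda wZ\|^2+\lambda^2\int(1-\psi^2)|w|^2\ \ge\ \|\nabla^{\top}w\|^2 .
\]
It suffices to show that $\mathcal E=o(\lambda^2)$. Expanding the square and using \eqref{lag}, we get
\[
\mathcal E=2\lambda^2\|w\|^2-2\re\langle i\lambda w,Zw\rangle+O(\lambda).
\]
An integration by parts gives
\[
\re\langle f,Zw\rangle=\lambda\im\langle f,w\rangle+O(\lambda)=-2y\lambda^2\|w\|^2+O(\lambda).
\]
Since $(\Delta-\lambda^2)w=f+2i\lambda yw-y^2w$, these two relations show that
\[
-y\mathcal E+O(\lambda)=\re\langle(\Delta-\lambda^2)w,Zw\rangle
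=\int\nabla Z(\nabla w,\nabla\bar w)-\frac12\int(\operatorname{div}Z)\,\mathcal L .
\]
By \eqref{class}, $\nabla Z(\nabla w,\nabla\bar w)\ge-C|\nabla^{\top}w|^2$ with $C$ independent of $\delta$. Also
$\operatorname{div}Z$ is the sum of $\psi m$ and a function to which \eqref{lag} applies. With the notation
$\mathcal L_0(w)=|\partial_rw|^2-\lambda^2|w|^2$, we obtain
\begin{equation}\label{mor}
y\mathcal E\le C\mathcal E+\frac12\int\psi m\,\mathcal L_0(w)+O(\lambda).
\end{equation}

\emph{Step 2: radial frequencies.} We cannot apply \eqref{lag} to $\psi m$, because we have no bound for
$\nabla^{\top}m$. Instead we use Fourier analysis in $r$ alone. Fix a small $\eps>0$. Let $W$ be $w$ times a
cut-off in $C_0^\infty(0,\infty)$ with values in $[0,1]$ that equals $1$ on $[\eps,R]$. By \eqref{class}, replacing
$w$ by $W$ in the integral in \eqref{mor} costs $O(\eps\lambda^2)+O_\eps(\lambda)$. Moreover
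$\|(\Delta-\lambda^2)W\|=O_\eps(\lambda)$.

Regard $W$ as a function on $\R\times S^{n-1}$. Outside a compact interval containing the support of the cut-off,
continue the metric of the spheres and the function $\psi m$ so that they are constant in $r$. All coefficients are
then bounded and Lipschitz in $r$, uniformly in $\omega$ and along the sequence.

Let $D=(i\lambda)^{-1}\partial_r$. Let $\sigma(\xi)$ be real and smooth, and equal to a constant or to $1/\xi$
outside a compact set. Then $\sigma(D)$ is a constant plus convolution with $\lambda\mathsf k(\lambda r)$, where
$\int(1+|t|)|\mathsf k(t)|\,\dd t<\infty$. It commutes exactly with the coordinate derivatives, and it commutes with
the coefficients up to operators of norm $O(1/\lambda)$. Consider $L^2$ with a weight that is Lipschitz in $r$ and
lies between positive constants. In such a space $\sigma(D)$ is therefore symmetric up to $O(1/\lambda)$ and has
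norm at most $\sup|\sigma|+O(1/\lambda)$.

Take $\sigma=0$ on $|\xi|\le1+\eps$ and $\sigma=1$ on $|\xi|\ge1+2\eps$. Put $W_2=\sigma(D)W$ and $W_1=W-W_2$.
Pairing $(\Delta-\lambda^2)W$ with $\sigma(D)^2W$ gives
\[
\|\nabla W_2\|^2-\lambda^2\|W_2\|^2=O_\eps(\lambda).
\]
On the other hand, the norm bound for a symbol that equals $1/\xi$ on $|\xi|\ge1+\eps$ gives
\[
\lambda\|W_2\|\le\big((1+\eps/2)^{-1}+O_\eps(1/\lambda)\big)\|\partial_rW_2\| .
\]
Hence $\|\partial_rW_2\|^2+\lambda^2\|W_2\|^2=O_\eps(\lambda)$.

Let $C_1\ge1+\sup|m|$ be a constant given by \eqref{class}. Take a compactly supported symbol that equals $\xi$ on
$|\xi|\le1+2\eps$ and is bounded by $1+3\eps$. The norm bound with the additional weight $\psi m+C_1$ gives
$\int(\psi m+C_1)\mathcal L_0(W_1)\le O(\eps\lambda^2)+O_\eps(\lambda)$. Therefore
\[
\int(\psi m+C_1)\,\mathcal L_0(W)\le O(\eps\lambda^2)+O_\eps(\lambda^{3/2}).
\]
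Finally, pairing $(\Delta-\lambda^2)W$ with $W$ gives
\[
-\int\mathcal L_0(W)=\|\nabla^{\top}W\|^2+O_\eps(\lambda)\le\mathcal E+O_\eps(\lambda).
\]
So \eqref{mor} becomes $(y-C-C_1/2)\,\mathcal E\le O(\eps\lambda^2)+O_\eps(\lambda^{3/2})$. As $\eps$ is arbitrary,
the lemma holds with $y_0=C+C_1/2$.
\end{proof}

\begin{lem}\label{pole}
The local counting function of $\widetilde M$ satisfies
$\widetilde N_x(\lambda)=c_n\lambda^n+o(\lambda^{n-1})$, uniformly under \eqref{class}.
\end{lem}

\begin{proof}
Since $\widetilde M$ is complete, \eqref{second} holds with $\varrho=1$ and $f=mu'$. The estimates following
\eqref{second}, now with $|m|\le Cr$, give
\begin{equation}\label{apriori}
|T(k^2)|\le C\lambda^{n-4}+C\lambda^{n-2}y^{-2}\qquad(\lambda/2\le|k|\le2\lambda,\ y=\im k>0).
\end{equation}
The first term on the right bounds the first integral in \eqref{second}.

Let $k=\lambda+iy$ with $y>y_0$ fixed. Let $f_\delta$ be $\lambda^{(3-n)/2}f$ times a cut-off that vanishes for
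$r\le\delta$ and equals $1$ for $r\ge2\delta$. By \eqref{hankel} and \eqref{class},
\[
\lambda^{2-n}T(z)=\lambda^{-1}\int f_\delta w+O(\delta)+o(1),\qquad
w=\lambda^{(3-n)/2}u+(\Delta-z)^{-1}f_\delta .
\]
On the support of $f_\delta$ we have $u''-iku'=-ik(u'-iku)-(n-1)u'/r$. So \eqref{hankel} and \eqref{class} also show
that $f_\delta$ satisfies the hypothesis of Lemma~\ref{out}. Both summands of $w$ satisfy its conclusion, the first
by \eqref{hankel}. Hence
\[
0=\int\operatorname{div}(f_\delta w\,\partial_r)=2i\lambda\int f_\delta w+o(\lambda^2).
\]
Since $\delta$ is arbitrary, $\lambda^{2-n}T((\lambda+\zeta)^2)\to0$ for $\zeta=iy$ with $y>y_0$. These functions of
$\zeta$ are holomorphic, and locally bounded in $\im\zeta>0$ by \eqref{apriori}. By Vitali's theorem they tend to
zero locally uniformly in $\im\zeta>0$.

Apply Lemma~\ref{taub} with $\mu=C/\lambda$ and $\beta_0=y_1/\lambda$, where $y_1>0$ is fixed. After the substitution
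$\beta=t/\lambda$, \eqref{apriori} and dominated convergence give
\[
\limsup\lambda^{1-n}|\widetilde N_x(\lambda)-c_n\lambda^n|\le Cy_1 .
\]
Now let $y_1\to0$. The estimate is uniform because the sequence was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bounded}]
Apply \eqref{comp} to $M$ and $\widetilde M$ on the ball $B_{R'}$, with $L$ fixed and $\alpha=R'-l/L$. By
Lemma~\ref{pole}, the measures $\lambda^{1-n}\dd\widetilde N_x(\lambda+s)$ converge vaguely to $nc_n\,\dd s$, and
$\widetilde N_x(\tau+1)-\widetilde N_x(\tau)\le C(1+\tau)^{n-1}$. The functions $b^\pm$ are bounded, continuous except
at $0$, and $O(|s|^{-n-1})$. So the right side of \eqref{comp} is $(nc_n\int b^\pm+o(1))\lambda^{n-1}$, uniformly.
By \eqref{mom} and Lemma~\ref{pole},
\[
\limsup_{\lambda\to\infty}\ \sup_{M,x}\ \lambda^{1-n}|N_x(\lambda)-c_n\lambda^n|\le nc_n\frac{\pi}{2(R'-l/L)} .
\]
Let $L\to\infty$ and $R'\to R$.
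\end{proof}

Theorem~\ref{bounded} is false under the one-sided hypotheses of Theorem~\ref{ricci}.

\begin{exm}\label{lens}
Let $V\in C_0^\infty(-1,1)$ be even and non-negative with integral one, and put $V_\eps(t)=\eps^{-1}V(t/\eps)$.
Solve $j''=(1-V_\eps)j$ with $j(0)=0$ and $j'(0)=1$. For $g\in H^1(\R)$ we have
$\int V_\eps g^2\le\sup g^2\le\frac12\int(g'^2+g^2)$, so this equation has no conjugate points. Hence the metric
$\dd r^2+j(r)^2\dd\omega^2$ satisfies the hypotheses of Theorem~\ref{ricci} at the origin, with $\kappa=1$ and
\emph{every} $R$. The function
\[
q=(n-1)\Big(\coth r-\frac{j'}j\Big)=\frac{n-1}{j\sinh r}\int_0^rV_\eps(s)j(s)\sinh s\,\dd s
\]
is non-negative, and on $[\eps,2\eps]$ it is bounded below by a positive constant independent of small $\eps$.

Let $p_t(r)$ be the heat kernel based at the origin and $p_t^{\Hy}(r)$ the hyperbolic one. Duhamel's formula gives
\[
p_t-p_t^{\Hy}=\int_0^te^{-(t-s)\Delta}\big(q\,|\partial_rp_s^{\Hy}|\big)\,\dd s\ge0 .
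\]
Take $t=\eps^2$. Insert $p_{t-s}\ge p_{t-s}^{\Hy}$ and keep only $t/3\le s\le2t/3$ and $\eps\le r\le2\eps$. This gives
$p_t(0)-(4\pi t)^{-n/2}\ge c\eps^{1-n}$ for small $\eps$, with $c>0$. The left side equals
\[
\int_0^\infty2t\lambda e^{-t\lambda^2}\big(N_x(\lambda)-c_n\lambda^n\big)\,\dd\lambda,
\]
and by Theorem~\ref{ricci} the range $\lambda\le\eps^{-1/2}$ contributes $o(\eps^{1-n})$. So there are
$\lambda_\eps\to\infty$ with $N_x(\lambda_\eps)-c_n\lambda_\eps^n\ge c'\lambda_\eps^{n-1}$, where $c'>0$ does not
depend on $R$.
\end{exm}

\section{Applications}

Let $M$ be closed, with volume $|M|$, eigenvalues $\lambda_0^2\le\lambda_1^2\le\dots$ and counting function
$N(\lambda)=\int_MN_x(\lambda)$. On a hyperbolic manifold whose shortest closed geodesic has length $\ell$, every ball of
radius $\ell/2$ is hyperbolic. Integrating \eqref{cf} therefore sharpens the corresponding bound in \cite{MS}.

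\begin{cor}
On a closed hyperbolic manifold, for all $\lambda\ge0$,
\[
\Big|\frac{N(\lambda)}{|M|}-N_{\Hy^n}(\lambda)\Big|\le nc_n\frac\pi\ell\Big(\lambda+\frac{8n}\ell\Big)^{n-1}.
\]
\end{cor}

Theorem~\ref{ricci} locates every eigenvalue up to a bounded error. It also extends Donnelly's bound from bounded
sectional curvature to a lower bound on the Ricci curvature.

\begin{cor}
Let $M$ be closed with $\Ric\ge-(n-1)\kappa^2$ and injectivity radius at least $\rho$. Put $\Lambda=\kappa+1/\rho$.
There is a constant $C_n$, depending only on $n$, such that for all $j\ge0$
\[
\Big|\lambda_j-\Big(\frac j{c_n|M|}\Big)^{1/n}\Big|\le C_n\Lambda,\qquad
\|\varphi_j\|_\infty^2\le C_n\Lambda(\lambda_j+\Lambda)^{n-1}.
\]
\end{cor}

\begin{proof}
Apply Theorem~\ref{ricci} with $R=\rho/2$. The second bound follows from
$|\varphi_j(x)|^2\le N_x(\lambda_j)-N_x(\lambda_j-0)$. After enlarging the constant, the theorem and $N_x\ge0$ give
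\[
c_n(\lambda-C_n\Lambda)_+^n\le N_x(\lambda)\le c_n(\lambda+C_n\Lambda)^n .
\]
Integrate over $M$ and use $N(\lambda_j-0)\le j<N(\lambda_j)$ to obtain the first bound.
\end{proof}

\end{document}
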